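# Capacity and the factorization of the percolation noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schramm and Smirnov proved that a scaling limit of planar percolation is determined by its restriction to the complement of a curve of finite length. We prove that a closed set has this property if and only if it has zero capacity in the kernel given by the inverse four-arm probability. On the triangular lattice this is the Riesz 5/4-capacity. The criterion follows from a two-sided estimate, uniform in the mesh: resampling an arbitrary set changes a crossing event with probability comparable to the capacity of the set. We also identify Tsirelson's noise-type completion of the critical percolation noise with an explicit algebra of planar sets.

## 1. Introduction

Consider site percolation on the triangular lattice, or bond percolation on the square lattice, with mesh $1/n$. The parameter is either critical or near-critical, the latter meaning that the correlation length is at least a constant times $n$ lattice steps. Fix a subsequential scaling limit in the quad-crossing space of [SS].

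For a quad $Q$ with image $[Q]$, let $f_Q$ be the indicator that $Q$ is crossed. For open $U\subset\mathbb C$, let $\mathcal F_U$ be generated by the null sets and the $f_Q$ with $[Q]\subset U$. Put $\mathcal F=\mathcal F_{\mathbb C}$. The σ-fields of the components of $U$ are independent and generate $\mathcal F_U$.

### Previous results

The Factorization Theorem of Schramm and Smirnov [SS, Theorem 1.19] states that
$$\mathcal F_{D\setminus\alpha}=\mathcal F_D \tag{1.1}$$
when $\alpha$ is a finite union of finite-length paths with finitely many double points. This is what makes the scaling limit a noise. Their Remark 1.8 indicates, without a detailed proof, that on the triangular lattice the threshold dimension for $\alpha$ is $5/4$. It relies on the theorem of Garban, Pete and Schramm [GPS] that the spectral sample has dimension $3/4$. I know of no sharper result, and of no necessary and sufficient condition on either lattice.

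Tsirelson [Ts] constructed a canonical completion of any noise. He wrote in [Ts, §1.6] that "it remains unclear how to relate the σ-fields belonging to the completion to something like planar domains".

### New results

Let $\pi(r,R)$ be the alternating four-arm probability between lattice radii $r$ and $R$, with $\pi(r,R)=1$ for $r\ge R$. Pass to a further subsequence along which
$$\varphi(2^{-j})=\lim_n\pi(2^{-j}n,n)$$
exists for all $j\ge0$. Extend $\varphi$ by linear interpolation, with $\varphi(0)=0$ and $\varphi=1$ on $[1,\infty)$. For a Borel set $K$ and a finite set $A$ of sites or bonds, define
$$\frac1{\operatorname{Cap}(K)}=\inf_\mu\iint\frac{d\mu(z)\,d\mu(z')}{\varphi(|z-z'|)},\qquad 
\frac1{\operatorname{Cap}_n(A)}=\min_\mu\sum_{x,y}\frac{\mu(x)\mu(y)}{\pi(|x-y|\vee1,n)} .$$
Here $\mu$ ranges over probability measures on the set, and $|x-y|$ is in lattice units. The capacity $\operatorname{Cap}$ is inner regular. It is also countably subadditive: split $\mu$ into pieces, drop the cross terms, and apply Cauchy–Schwarz.

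On the triangular lattice, $\pi(1,n)\asymp n^{-5/4}$ by [DGLZ], together with [Ke] in the near-critical case. There $\varphi(r)\asymp r^{5/4}$ for $r\le1$, so $\operatorname{Cap}$ is locally comparable to the Riesz $5/4$-capacity.

**Theorem 1.** Let $D$ be open and let $K$ be relatively closed in $D$. Then
$$\mathcal F_{D\setminus K}=\mathcal F_D\quad\Longleftrightarrow\quad\operatorname{Cap}(K)=0 .$$

For compact $K$, put $v_Q(K)=\mathbb E\operatorname{Var}(f_Q\mid\mathcal F_{\mathbb C\setminus K})$.

**Theorem 2.** Let $Z$ be a compact subset of the interior of $[Q]$. The following hold with constants depending only on $Q$, $Z$ and the model.

(a) For all large $n$ and every set $A$ of sites or bonds in $Z$, the probability that resampling $A$ changes $f_Q$ is comparable to $\operatorname{Cap}_n(A)$.

(b) For every compact $K\subset Z$, $v_Q(K)\asymp\operatorname{Cap}(K)$.

On the triangular lattice, classical facts about Riesz capacity [Ca, Ma] give the following examples.

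- Factorization holds across every closed set of σ-finite $5/4$-dimensional Hausdorff measure. This includes self-similar curves of dimension exactly $5/4$.
- It fails across the von Koch snowflake, whose dimension is $1.26\ldots$.
- Dimension alone does not decide. Take the four-corner Cantor set whose $4^j$ squares of generation $j$ have side $(4^{-j}j^\beta)^{4/5}$ for large $j$. It has dimension $5/4$ for every $\beta$, and factorization holds exactly when $\beta\le1$. For $0<\beta\le1$ its $5/4$-dimensional measure is infinite, so a union bound over a covering, as in [SS], cannot prove this.

For the third theorem, a *polygon* is a finite union of half-open dyadic squares, or the complement of such a union. Write $\mathcal F_P=\mathcal F_{\operatorname{int}P}$. Consider σ-fields of the form
$$\liminf_j\mathcal F_{P_j}=\bigvee_k\bigcap_{j\ge k}\mathcal F_{P_j}.$$
The *noise-type completion* $\mathbb B$ consists of those $\mathcal X$ of this form for which some $\mathcal Y$ of this form has $\mathcal X\cap\mathcal Y$ trivial and $\mathcal X\vee\mathcal Y=\mathcal F$. By [Ts, Theorem 1.7], $\mathbb B$ is a Boolean algebra under $\cap$ and $\vee$, and complementary elements are independent.

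Call a Borel set $E$ a *quasi-polygon* if, for every bounded $Z$ and every $\varepsilon>0$, there are a polygon $P$ and an open set $O$ with $(E\triangle P)\cap Z\subset O$ and $\operatorname{Cap}(O)<\varepsilon$. Quasi-polygons form a Boolean algebra.

**Theorem 3.** At criticality, $P\mapsto\mathcal F_P$ extends to a Boolean homomorphism $E\mapsto\mathcal F[E]$ from the quasi-polygons onto $\mathbb B$. Moreover, $\mathcal F[E]=\mathcal F[E']$ if and only if $\operatorname{Cap}(E\triangle E')=0$.

### Method

The lower bound in Theorem 2 is a routine second moment estimate. The work lies in the upper bound. We extend Kesten's arm separation to the effect of resampling an arbitrary set (§3). This gives a correlation inequality for the spectral sample (§4). That inequality replaces independence in a recursion modelled on Lyons' capacity criterion for percolation on trees [Ly] (§5).

## 2. Preliminaries

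### The lattice

Both models are site percolation on a triangulation of $\mathbb Z^2$ with one diagonal in each unit square. For the triangular lattice the diagonals are parallel.

For the bond model we use the adjacency graph of the tiling in [SS, Figure 2]. Sites with two even coordinates are always open, and those with two odd coordinates are always closed. The remaining sites are random, and the diagonals join random sites. A set called $A$ always consists of random sites.

These coordinates differ from the usual ones by a linear map, which affects only constants. On the lattice, $|\cdot|$ is the sup norm, $\Lambda_r(x)=\{y:|y-x|\le r\}$ and $\partial\Lambda_r(x)=\{y:|y-x|=r\}$.

All scales below are $O(n)$. At these scales we use the RSW estimates and the following standard facts; see [Ke], [No], [We] and [GPS, §2.2]. Here $\gamma>0$ is a constant.

**(F1)** Changing the centre, or changing the radii by bounded factors, changes $\pi$ by a bounded factor. For $r\le s\le R$,
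$$\pi(r,R)\asymp\pi(r,s)\pi(s,R),\qquad c(r/R)^{2-\gamma}\le\pi(r,R)\le C(r/R)^{1+\gamma}.$$
For the square lattice, the last bound is Garban's [SS, Appendix B].

**(F2)** Consider a half-annulus with radii $r,R$ in a coordinate half-plane. The probability that it has three disjoint monochromatic crossings, not all of one colour, is at most $C(r/R)^{1+\gamma}$.

**(F3)** Let $r\ge100$ and $R\ge5r$. With probability at least $c\pi(r,R)$, the annulus between $\partial\Lambda_r(x)$ and $\partial\Lambda_R(x)$ contains four arms as follows. Open arms join left side to left side and right side to right side. Closed arms join top to top and bottom to bottom. Each arm stays within $r/10$ of its half-axis inside $\Lambda_{2r}(x)$, and within $R/10$ of it outside $\Lambda_{R/2}(x)$.

**(F4)** For $Q,Z$ as in Theorem 2, a random site in $Z$ is pivotal for $f_Q$ with probability comparable to $\pi(1,n)$.

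### Resampling

Let $\omega,\tilde\omega$ be independent configurations. Let $\omega^A$ equal $\tilde\omega$ on $A$ and $\omega$ elsewhere. Expand a $\{0,1\}$-valued function $f$ in the orthonormal product basis, and let $\sigma(\{S\})=\hat f(S)^2$ be its spectral measure. By orthogonality,
$$h(A):=\sigma(S\text{ meets }A)=\mathbb E\operatorname{Var}(f\mid\omega|_{A^c})=\mathbb P\big(f(\omega)=1,\ f(\omega^A)=0\big).$$
For disjoint $A,A'$ we have likewise
$$J(A,A'):=\sigma(S\text{ meets both }A\text{ and }A')=\tfrac14\mathbb E\Big[\big(f(\omega)-f(\omega^A)-f(\omega^{A'})+f(\omega^{A\cup A'})\big)^2\Big]. \tag{2.1}$$
In particular, $h$ is increasing and subadditive, and $J$ is increasing in each argument.

### Gluing

A *port* $(z,s)$ is the pair of boxes $\Lambda_s(z)\subset\Lambda_{2s}(z)$. A *channel* between ports $(z,s)$ and $(z',s')$ is the union of their outer boxes and the $w$-neighbourhood of a polygonal arc from $z$ to $z'$, where $w\le\min(s,s')$.

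The channel is *open* if it contains a connected open set which includes, in each port, a circuit around the inner box. An open path that meets $\Lambda_s(z)$ and leaves $\Lambda_{2s}(z)$ then meets this set. *Closed* channels are defined in the same way.

Suppose $w$ exceeds an absolute constant. By RSW and Harris' inequality, each of these two events has probability bounded below in terms of the ratio $(s+s'+\text{length})/w$.

The next lemma is the usual generalized FKG inequality, stated for two configurations.

**Lemma 4.** Let $\mathcal O$ be an increasing event of $\omega$ determined by a set of sites $U$. Let $\mathcal C$ be a decreasing event of $\omega^A$ determined by a set $U'$. Prescribe some channels, with union $X$, to be open, and others, with union $Y$, to be closed. Suppose that $X\cap Y$, $X\cap(U'\cup A)$ and $Y\cap(U\cup A)$ are empty. Then, given $\mathcal O\cap\mathcal C$, all the prescriptions hold with probability at least the product of their unconditional probabilities.

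*Proof.* The two configurations agree on $X\cup Y$. Condition on all the variables outside $X\cup Y$. Then $\mathcal O$ is an increasing event of the sites in $X$, and $\mathcal C$ is a decreasing event of the sites in $Y$. Apply Harris' inequality in $X$ and in $Y$, multiply, and average. ∎

## 3. Separation for an arbitrary resampled set

Let $\Lambda$ be a box and $A\subset\Lambda\setminus\partial\Lambda$. Let $\operatorname{Sw}(A,\Lambda)$ be the event that some two sites of $\partial\Lambda$ are joined in $\Lambda$ by an $\omega$-open path, but not by an $\omega^A$-open path.

If this event fails, every passage of an $\omega$-open path through the interior of $\Lambda$ can be replaced by an $\omega^A$-open one. Hence
$$\operatorname{Sw}(A,\Lambda')\subset\operatorname{Sw}(A,\Lambda)\quad\text{for }\Lambda'\supset\Lambda. \tag{3.1}$$
For the same reason, if the tiles of $\Lambda$ lie in the interior of $[Q]$, then
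$$\{f_Q(\omega)=1,\ f_Q(\omega^A)=0\}\subset\operatorname{Sw}(A,\Lambda). \tag{3.2}$$
Resampling the parts of a partition $A=\bigcup A_i$ one at a time gives
$$\mathbb P(\operatorname{Sw}(A,\Lambda))\le\sum_i\mathbb P(\operatorname{Sw}(A_i,\Lambda)). \tag{3.3}$$

Let $r$ be a power of two and $A\subset\Lambda_r(x)$. The *cross* at $(x,r)$ consists of the rectangles
$$H=x+[-80r,80r]\times[-8r,8r],\qquad V=x+[-8r,8r]\times[-80r,80r].$$
Define
$$a(A;x,r)=\mathbb P\big(\operatorname{Sw}(A,\Lambda_{4r}(x))\big),$$
$$b(A;x,r)=\mathbb P\big(H\text{ has an }\omega\text{-open left–right crossing, and }V\text{ has an }\omega^A\text{-closed top–bottom crossing}\big),$$
$$b^*(A;x,r)=\max_{A'\subset A}b(A';x,r).$$

**Proposition 5.** There is a constant $C_*$ such that $a(A;x,r)\le C_*\,b^*(A;x,r)$ for all $A,x,r$.

We first prove this up to an error term.

**Lemma 6.** For every $\delta>0$ there are $C_\delta$ and $r_\delta$ such that, for $r\ge r_\delta$,
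$$a(A;x,r)\le C_\delta\, b(A;x,r)+\delta\,\mathbb P\big(\operatorname{Sw}(A,\Lambda_{2r}(x))\big).$$

*Proof.* Write $\Lambda=\Lambda_{4r}(x)$. Let $d=\varepsilon r$ and $t=\varepsilon'r$, where $\varepsilon'\ll\varepsilon\ll1$ are powers of two.

*A good event.* For $z\in\partial\Lambda$, let $T(z;u,u')$ be the event that $\Lambda$ contains three disjoint monochromatic crossings from $\partial\Lambda_u(z)$ to $\partial\Lambda_{u'}(z)$, not all of one colour. Let $G$ be the event that neither $T(z;3d,r)$ nor $T(z;10t,d/2)$ occurs for any $z\in\partial\Lambda$.

Apply (F2) at the points of a $d$-net and of a $t$-net of $\partial\Lambda$. This gives
$$\mathbb P(G^c)\le C\varepsilon^\gamma+C\varepsilon^{-1}(\varepsilon'/\varepsilon)^\gamma .$$
Choose $\varepsilon$, and then $\varepsilon'$, to make this at most $\delta$. The event $G$ does not involve $\Lambda_{2r}(x)$. By (3.1) and independence, it remains to prove
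$$\mathbb P(\operatorname{Sw}(A,\Lambda)\cap G)\le C_\delta\, b(A;x,r). \tag{3.4}$$

*Separating the endpoints.* Suppose $\operatorname{Sw}(A,\Lambda)\cap G$ occurs. By planar duality there are $z_1,z_2,z_3,z_4\in\partial\Lambda$, in counterclockwise order, with the following connections in $\Lambda$: an $\omega$-open path joins $z_1$ to $z_3$, and an $\omega^A$-closed path joins $z_2$ to $z_4$. The two paths share a site, which must belong to $A$. So each $z_i$ belongs to a cluster crossing the annulus $\Lambda\setminus\Lambda_{2r}(x)$. In this annulus the two configurations agree.

The interfaces that cross the annulus cut it into sectors, and cut $\partial\Lambda$ into corresponding arcs. Each sector contains exactly one crossing cluster. Indeed, no interface separates the two sides of the sector, and every other cluster in it is cut off by a non-crossing interface. The crossing cluster runs along both sides, so it contains the first and last sites of the arc. Consecutive sectors have crossing clusters of opposite colours.

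The $z_i$ alternate in colour, so they lie in four different arcs. Replace each $z_i$ by the first site of its arc. This preserves their cyclic order and both connections.

The new points are at mutual distance at least $d$. Otherwise there would be two consecutive arcs whose first sites $z,z'$ are within $2d$ of each other. Then the predecessor of $z$, the site $z$, and the site $z'$ would belong to three distinct crossing clusters of alternating colours. This would give $T(z;3d,r)$.

Take a simple $\omega$-open path $\ell$ from $z_1$ to $z_3$ and a simple $\omega^A$-closed path $\ell'$ from $z_2$ to $z_4$, both in $\Lambda$. Suppose $\ell'$ came to distance less than $10t$ from $z_1$. It would then cross from $\partial\Lambda_{10t}(z_1)$ to $\partial\Lambda_{d/2}(z_1)$ twice, disjointly. Together with $\ell$, this would give $T(z_1;10t,d/2)$. Arguing in the same way at each $z_i$, we see that each path stays at distance at least $10t$ from the endpoints of the other.

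*Gluing.* Choose $w_i\in\partial\Lambda\cap(x+t\mathbb Z^2)$ within $t$ of $z_i$. The following two events occur.

- $\mathcal O$: an $\omega$-open path joins $\Lambda_t(w_1)$ to $\Lambda_t(w_3)$ in $\Lambda\setminus(\Lambda_{2t}(w_2)\cup\Lambda_{2t}(w_4))$.
- $\mathcal C$: an $\omega^A$-closed path joins $\Lambda_t(w_2)$ to $\Lambda_t(w_4)$ in $\Lambda\setminus(\Lambda_{2t}(w_1)\cup\Lambda_{2t}(w_3))$.

Fix a possible quadruple $(w_i)$. Draw four disjoint channels from the ports $(w_i,t)$ that meet $\Lambda$ only in these ports. They run inside $\Lambda_{7r}(x)$ to the right, top, left and bottom half-axes respectively, and then follow these half-axes to distance $100r$. This is possible because the cyclic orders agree.

If $\mathcal O\cap\mathcal C$ occurs and the channels are open, closed, open and closed respectively, then the event defining $b$ occurs. After rescaling by $r$, the quadruples range over a finite set that depends only on $\delta$. So for $r\ge r_\delta$, Lemma 4 gives $\mathbb P(\mathcal O\cap\mathcal C)\le C'_\delta\, b(A;x,r)$. Summing over the quadruples proves (3.4). ∎

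*Proof of Proposition 5.* There is a constant $C_0$ such that, for large $r$, $x'\in\Lambda_r(x)$ and $A'\subset\Lambda_{r/16}(x')\cap\Lambda_r(x)$,
$$b(A';x',r/16)\le C_0\,b(A';x,r). \tag{3.5}$$
To see this, attach straight horizontal open channels of length $100r$ at the ports $(x'\pm(5r,0),r/2)$. Attach straight vertical closed channels at the ports $(x'\pm(0,5r),r/2)$. Then apply Lemma 4.

Fix $\delta=1/(512C_0)$. Take $r_0$ so that Lemma 6 and (3.5) hold for $r>r_0$.

Suppose $r\le r_0$ and $y\in A$. Then $b(\{y\};x,r)\ge c(r_0)$, because we can prescribe an open and a closed crossing that meet only at $y$. Choose $C_*\ge\max(2C_\delta,1/c(r_0))$. This settles the case $r\le r_0$.

For $r>r_0$ we use induction. Partition $A$ into $256$ sets $A_i\subset\Lambda_{r/16}(x_i)$ with $x_i\in\Lambda_r(x)$. Note that $\Lambda_{r/4}(x_i)\subset\Lambda_{2r}(x)$. By (3.3), (3.1), the induction hypothesis and (3.5),
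$$\mathbb P\big(\operatorname{Sw}(A,\Lambda_{2r}(x))\big)\le\sum_i a(A_i;x_i,r/16)\le256\,C_*C_0\,b^*(A;x,r).$$
Lemma 6 now gives $a\le(C_\delta+C_*/2)\,b^*\le C_*b^*$. ∎

## 4. A correlation inequality

Let $N$ be a power of two. In this section and in Proposition 9, $f$ is the indicator of an open left–right crossing of $\Lambda_{80N}(0)$, and all sets lie in $[0,N)^2$.

Two dyadic squares of side $\rho$, with lower left corners $x_1,x_2$, form a *Whitney pair* if $1000\rho\le|x_1-x_2|\le3000\rho$.

**Lemma 7.** There are a constant $C$ and a power of two $\rho_0$ with the following property. If $A_1,A_2$ lie in the two squares of a Whitney pair of side $\rho\ge\rho_0$, then
$$h(A_1)h(A_2)\le C\,\pi(\rho,N)\,J(A_1,A_2).$$

*Proof.* Suppose $f(\omega)=1$ and $f(\omega^{A_i})=0$. Then $\operatorname{Sw}(A_i,\Lambda_{4\rho}(x_i))$ occurs. Also, the open crossing in $\omega$ and the closed crossing in $\omega^{A_i}$ both visit $A_i$. So there are four alternating arms from $\partial\Lambda_{4\rho+1}(x_i)$ to $\partial\Lambda_N(x_i)$. These two events are independent. By Proposition 5,
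$$h(A_i)\le C\,\pi(\rho,N)\,b^*(A_i;x_i,\rho). \tag{4.1}$$

Choose $A_i'\subset A_i$ attaining $b^*$. Put $R=10^4\rho$, which is at most $10N$. Consider three independent events: the two events defining $b(A_i';x_i,\rho)$, and the event in (F3) around $x_1$ with radii $R$ and $50N$. Their intersection has the form $\mathcal O\cap\mathcal C$ of Lemma 4, with $A=A_1'\cup A_2'$.

Put ports of size $8\rho$ at the ends of the two crosses. Put ports of sizes $R/10$ and $5N$ at the midpoints of the inner and outer sides of the annulus. By the constraints in (F3), each port is disjoint from the sites that determine the event of the opposite colour. Now add the following channels.

- Open channels join, in series, the left arm, the horizontal bar of the first cross, the horizontal bar of the second cross, and the right arm.
- Closed channels join the top arm to the top of each cross, and the bottom arm to the bottom of each cross.
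- Straight channels of the corresponding colours prolong the four arms beyond the sides of $\Lambda_{80N}(0)$.

We can draw these so that channels of opposite colours are disjoint, and so that each channel meets the crosses and the annulus only in its own ports. This is evident when the crosses lie side by side horizontally. The general case follows by an isotopy that translates the two crosses.

There are finitely many values of $(x_2-x_1)/\rho$. Hence the channel probabilities are bounded below uniformly, once $\rho\ge\rho_0$.

On the resulting event, $f(\omega)=1$. Moreover, resampling either set creates a closed top–bottom crossing that avoids the other set. Therefore
$$f(\omega^{A_1'})=f(\omega^{A_2'})=f(\omega^{A_1'\cup A_2'})=0 .$$
By (2.1), Lemma 4 and the monotonicity of $J$,
$$J(A_1,A_2)\ge c\,\pi(\rho,N)\,b^*(A_1;x_1,\rho)\,b^*(A_2;x_2,\rho).$$
Combining this with (4.1) proves the lemma. ∎

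Next we allow the two squares to be adjacent. This step uses the fact that the four-arm exponent exceeds one. Call a set *sparse* if its points are at mutual distance at least $m=1001\rho_0$.

**Lemma 8.** Let $A_1,A_2$ lie in different children of a dyadic square of side $r$, and suppose that $A_1\cup A_2$ is sparse. Then
$$h(A_1)h(A_2)\le C\,\pi(r,N)\,J(A_1,A_2).$$

*Proof.* Order the sites. Let $\nu_i(x)$ be the $\sigma$-measure of those $S$ whose first point in $A_i$ is $x$. Then $\nu_i$ has total mass $h(A_i)$, and $\nu_i(D)\le h(A_i\cap D)$ for every $D$.

Each $(x,y)\in A_1\times A_2$ lies in a Whitney pair of side $\rho$ with $\rho_0\le\rho\le r/2$. Indeed, take the power of two with $1001\rho\le|x-y|<2002\rho$.

If a Whitney pair has one square in each of the two children, then it lies within $C\rho$ of a line separating them. So there are at most $Cr/\rho$ such pairs of side $\rho$. By Lemma 7 and the monotonicity of $J$,
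$$h(A_1)h(A_2)\le\sum_{(D_1,D_2)}\nu_1(D_1)\nu_2(D_2)\le C\,J(A_1,A_2)\sum_{\rho\le r}\frac r\rho\,\pi(\rho,N).$$
By (F1), the last sum is at most $C\pi(r,N)\sum_{\rho\le r}(\rho/r)^\gamma\le C'\pi(r,N)$. ∎

## 5. The capacity estimate on the lattice

**Proposition 9.** For every $A\subset[0,N)^2$, we have $a(A;0,N)\le C\operatorname{Cap}_N(A)$.

*Proof.* For $A'\subset A$ we have $b(A';0,N)\le h(A')\le h(A)$. By Proposition 5, it suffices to prove $h(A)\le C\operatorname{Cap}_N(A)$. Splitting $A$ into its $m^2$ residue classes modulo $m$, we may assume that $A$ is sparse. We may also assume $h(A)>0$.

Let $\rho(x,y)$ be the side of the smallest dyadic square containing $x$ and $y$, with $\rho(x,x)=1$. Define the tree energy
$$\mathcal T(\mu)=\sum_{x,y}\frac{\mu(x)\mu(y)}{\pi(\rho(x,y),N)} .$$
For a dyadic square $D$, write $h_D=h(A\cap D)$. We claim that there is a constant $c_1>0$ such that, whenever $h_D>0$, some probability measure $\mu_D$ on $A\cap D$ satisfies
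$$c_1\mathcal T(\mu_D)\le1/h_D. \tag{5.1}$$

For a single site this follows from $h(\{x\})\le C\pi(1,N)$.

Let $D$ have side $r\ge2$. Let $D_i$ be those of its children with $h_i:=h_{D_i}>0$, and put $\Sigma=\sum h_i$ and $\theta_i=h_i/\Sigma$. Let $k(S)\le4$ be the number of sets $A\cap D_i$ met by $S$. Since $(k-1)^+\ge k(k-1)/4$, Lemma 8 gives, for small $c_1$,
$$\Sigma-h_D=\int(k-1)^+\,d\sigma\ \ge\ \frac14\sum_{i\ne j}J(A\cap D_i,A\cap D_j)\ \ge\ \frac{c_1}{\pi(r,N)}\sum_{i\ne j}h_ih_j .$$
Use $1/h_D\ge1/\Sigma+(\Sigma-h_D)/\Sigma^2$ and $1/\Sigma=\sum\theta_i^2/h_i$ to get
$$\frac1{h_D}\ge\sum_i\frac{\theta_i^2}{h_i}+\frac{c_1}{\pi(r,N)}\sum_{i\ne j}\theta_i\theta_j .$$
On the other hand, the measure $\mu_D=\sum\theta_i\mu_{D_i}$ satisfies
$$\mathcal T(\mu_D)=\sum_i\theta_i^2\,\mathcal T(\mu_{D_i})+\frac1{\pi(r,N)}\sum_{i\ne j}\theta_i\theta_j .$$
This proves (5.1) by induction.

It remains to compare the two energies, which we do as in [PP]. Let $\rho$ be the least power of two with $\rho\ge|x-y|\vee1$. Then $x$ and $y$ lie in equal or touching dyadic squares of side $\rho$. Using $2uu'\le u^2+u'^2$, we obtain
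$$\sum_{x,y}\frac{\mu(x)\mu(y)}{\pi(|x-y|\vee1,N)}\le C\sum_{\rho\le N}\ \sum_{D\text{ of side }\rho}\frac{\mu(D)^2}{\pi(\rho,N)}
=C\sum_{x,y}\mu(x)\mu(y)\sum_{\rho(x,y)\le\rho\le N}\frac1{\pi(\rho,N)} .$$
By (F1), the inner sum is at most $C/\pi(\rho(x,y),N)$. So the left side is at most $C\mathcal T(\mu)$. Now apply (5.1) with $D=[0,N)^2$. ∎

*Proof of Theorem 2(a).* From now on $h=h^n_Q$ and $\sigma$ refer to $f_Q$ at mesh $1/n$. The probability in the theorem is $2h^n_Q(A)$.

We prove the upper bound in a form that is uniform over scales. Let $r\le1$ and $0<\delta<1$. Suppose that, in macroscopic units, $A\subset[Q]$ has diameter at most $r/\delta$ and distance at least $\delta r$ from $\partial Q$.

Take a power of two $N$ comparable to a small multiple of $\delta rn$. Cover $A$ by at most $C_\delta$ even translates of $[0,N)^2$. Apply (3.2) and Proposition 9 to each piece. On each piece, $\operatorname{Cap}_n\asymp\pi(N,n)\operatorname{Cap}_N$ by (F1). Hence, for large $n$,
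$$h^n_Q(A)\le C_\delta\operatorname{Cap}_n(A)/\pi(rn,n), \tag{5.2}$$
where $C_\delta$ does not depend on $Q$ or $r$. The case $r=1$ is the required upper bound.

For the lower bound, (F4) gives $\sigma(x\in S)\asymp\pi(1,n)$ for $x\in A$. Suppose that the second difference in (2.1) for $\{x\},\{y\}$ is nonzero. Then each of the two sites is pivotal for some state of the other.

This forces four arms around each site up to a distance comparable to $|x-y|$. If $|x-y|$ is less than a small multiple of $n$, it also forces four arms from $\partial\Lambda_{2|x-y|}(x)$ to a distance comparable to $n$. By independence and (F1),
$$\sigma(x,y\in S)\le C\,\pi(1,n)^2/\pi(|x-y|\vee1,n).$$
This bound also holds for $x=y$. Let $\mu$ be the minimizing measure on $A$. By Cauchy–Schwarz,
$$h^n_Q(A)\ge\frac{\big(\int\mu(S)\,d\sigma\big)^2}{\int\mu(S)^2\,d\sigma}\ge c\operatorname{Cap}_n(A).\qquad∎$$

## 6. The scaling limit

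Besides (1.1), we use two facts from [SS]. Joint laws of finitely many crossing indicators converge (Corollary 5.2). The crossing events of smooth quads in $D$ generate $\mathcal F_D$ (Theorem 1.13).

For $P\subset\mathbb C$, let $P^n$ be the set of random sites in $P$ at mesh $1/n$.

**Lemma 10.** If $P$ is a finite union of closed squares, then $h^n_Q(P^n)\to v_Q(P)$.

*Proof.* By (1.1), $f_Q$ is within $\varepsilon$ in $L^2$ of a function $g(X,Y)$. Here $X$ and $Y$ are finite vectors of crossing indicators of quads in $\operatorname{int}P$ and in $\mathbb C\setminus P$ respectively. The same approximation holds on the lattice for large $n$.

For large $n$, $X$ depends only on $P^n$, and $Y$ depends only on its complement. So, both on the lattice and in the limit, the expected conditional variance of $g$ given the outside of $P$ is $\mathbb E\operatorname{Var}(g(X,Y)\mid Y)$. This quantity converges. The square root of the expected conditional variance is $1$-Lipschitz in $L^2$. Let $\varepsilon\to0$. ∎

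If compact sets $K_j$ decrease to $K$, then $\mathcal F_{\mathbb C\setminus K_j}$ increases to $\mathcal F_{\mathbb C\setminus K}$. By martingale convergence,
$$v_Q(K_j)\downarrow v_Q(K). \tag{6.1}$$
Together with Lemma 10, this shows that $v_Q$ is subadditive on compact sets.

*Proof of Theorem 2(b).* Let $P_j$ be the union of the closed dyadic squares of side $2^{-j}$ that meet $K$.

*Upper bound.* Suppose $v_Q(K)>0$. Choose $n_j\to\infty$ such that $h^{n_j}_Q(P_j^{n_j})\to v_Q(K)$. Let $\mu_j$ minimize the lattice energy on $P_j^{n_j}$. Along a subsequence, $\mu_j$ converges weakly to a probability measure $\mu$ on $K$.

Fix $s>0$. The kernel $1/\varphi(|z-z'|\vee s)$ is continuous. For large $j$ it is at most $C$ times the lattice kernel, with $C$ independent of $s$. Letting $j\to\infty$ and then $s\to0$, we see that the energy of $\mu$ is at most $C\limsup_j1/\operatorname{Cap}_{n_j}(P_j^{n_j})$. So (5.2) gives
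$$v_Q(K)\le C_\delta\operatorname{Cap}(K)/\varphi(r) \tag{6.2}$$
whenever $r\le1$ and $K\subset[Q]$ has diameter at most $r/\delta$ and distance at least $\delta r$ from $\partial Q$. Take $r=1$.

*Lower bound.* Let $\mu$ be a probability measure on $K$. Spread the mass of each half-open dyadic square of side $s=2^{-j}$ evenly over its random sites.

For two squares that do not touch, the lattice and continuum kernels are comparable when $n$ is large. For equal or touching squares, the lower bound in (F1) shows that the average of the lattice kernel is at most $C/\varphi(s)$. The continuum kernel is at least $c/\varphi(s)$ there. Hence
$$\liminf_n\operatorname{Cap}_n(P_j^n)\ge c\operatorname{Cap}(K), \tag{6.3}$$
with $c$ independent of $j$ and $K$. Now apply Theorem 2(a), Lemma 10 and (6.1). ∎

*Proof of Theorem 1.* Suppose $\operatorname{Cap}(K)>0$. Then some compact $K_0\subset K$ of positive capacity lies in the interior of a square $[Q]\subset D$. By Theorem 2(b), $f_Q$ is not measurable with respect to $\mathcal F_{\mathbb C\setminus K_0}$, which contains $\mathcal F_{D\setminus K}$.

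Conversely, suppose $\operatorname{Cap}(K)=0$. Let $Q$ be a smooth quad in $D$ with interior $U$, and put $K'=(K\cap[Q])\cup\partial Q$. Let $L_s$ be the closed $s$-neighbourhood of $\partial Q$.

The set $K'$ is covered by $L_s$ and a compact subset of $K\cap U$. By subadditivity and Theorem 2(b), $v_Q(K')\le v_Q(L_s)$. By (6.1) and (1.1), $v_Q(L_s)\to v_Q(\partial Q)=0$ as $s\to0$.

Thus $f_Q$ is measurable with respect to $\mathcal F_{U\setminus K}\vee\mathcal F_{\mathbb C\setminus[Q]}$. The second σ-field is independent of $f_Q$ and $\mathcal F_{U\setminus K}$ taken together. Hence $f_Q$ is $\mathcal F_{U\setminus K}$-measurable. These indicators generate $\mathcal F_D$. ∎

## 7. The completion

In this section percolation is critical. We write $B(z,r)$ for the open axis-parallel square with centre $z$ and half-side $r$.

### Spectral sets

We recall Tsirelson's spectral construction; compare [GPS, §10]. By (1.1), the σ-fields of the dyadic squares of side $2^{-j}$ are independent and generate $\mathcal F$. The Hoeffding decomposition therefore splits $L^2$ into orthogonal subspaces indexed by finite sets of such squares.

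These decompositions are consistent: a square belongs to the index at one level exactly when one of its children does at the next level. Apply Kolmogorov extension, and intersect over all levels the unions of the closed squares. This gives a projection-valued measure $\Pi$ on compact sets $S\subset\mathbb C$, including the empty set.

Such a set lies in an open set $U$ exactly when its closed squares at some level do. Hence
$$\Pi\{S\subset U\}=\mathbb E[\,\cdot\mid\mathcal F_U].$$
Write $\sigma_g=\|\Pi(\cdot)g\|^2$, and $\sigma_Q=\sigma_{f_Q}$. We record four consequences.

- For compact $K$, $\sigma_Q(S\text{ meets }K)=v_Q(K)$.
- Almost every $S$ avoids the boundaries of all polygons.
- For smooth $Q$, $\sigma_Q$-almost every $S$ lies in the interior of $[Q]$.
- A Borel set is avoided by $\Pi$-almost every $S$ if and only if it has zero capacity.

The last one follows from Theorem 1 and Choquet's capacitability theorem. By that theorem, a Borel set that is met with positive measure has a compact subset that is met with positive measure.

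**Lemma 11.** (a) Let $\mathcal X,\mathcal Y\in\mathbb B$ be complementary, $g_1\in L^2(\mathcal X)$ and $g_2\in L^2(\mathcal Y)$. Then $\sigma_{g_1g_2}$ is the image of $\sigma_{g_1}\otimes\sigma_{g_2}$ under $(S_1,S_2)\mapsto S_1\cup S_2$.

(b) For all $g_1,g_2\in L^2$, the sets $S_1$ and $S_2$ are disjoint $\sigma_{g_1}\otimes\sigma_{g_2}$-almost everywhere.

*Proof.* (a) Let $P$ be a polygon. The four intersections of $\mathcal X$ or $\mathcal Y$ with $\mathcal F_P$ or $\mathcal F_{P^c}$ are independent. Each of $\mathcal X,\mathcal Y,\mathcal F_P$ is the join of two of them. Hence
$$\sigma_{g_1g_2}(S\subset P)=\sigma_{g_1}(S\subset P)\,\sigma_{g_2}(S\subset P).$$
The events $\{S\subset\operatorname{int}P\}$ form a generating π-system, so (a) follows.

(b) The measure $\sigma_g$ is continuous in $g$ in total variation. So we may assume that $g_1,g_2$ are functions of the crossing indicators of finitely many smooth quads $Q_i$. Their spectral sets then lie in a bounded region and avoid $\Gamma=\bigcup\partial Q_i$.

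Let $D$ be a closed square of side $s$ at distance at least $d$ from $\Gamma$. Since $g_k$ is a Lipschitz function of the indicators,
$$\sigma_{g_k}(S\text{ meets }D)\le C\sum_i v_{Q_i}(D)\le C_d\,\varphi(s).$$
Sum over a grid of such squares. The measure of the event that $S_1$ and $S_2$ meet at distance more than $2d$ from $\Gamma$ is at most $C_d\,s^{-2}\varphi(s)^2$. By (F1) this tends to zero with $s$. Let $d\to0$. ∎

### A density lemma

We use the following estimates from [GPS, Lemma 2.2 and Propositions 5.2, 5.3]. Work on the lattice with $rn$ large. Let $B=\overline{B(z,3r)}\subset[Q]$, and let $W$ be a set of sites outside $B$. There is a number $\lambda$ such that, for all random sites $x,y$ in $B(z,r)$,
$$\sigma(S\text{ meets }B,\ S\cap W=\emptyset)\le C\lambda,$$
$$\sigma(x\in S,\ S\cap W=\emptyset)\ge c\lambda\,\pi(1,rn),$$
$$\sigma(x,y\in S,\ S\cap W=\emptyset)\le C\lambda\,\pi(1,rn)\,\pi(1,|x-y|).$$
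The constants are absolute.

Let $r\le1$, let $K\subset B(z,r)$ be compact, and let $W$ be σ-compact and disjoint from $B$. We claim that in the scaling limit
$$\sigma_Q(S\text{ meets }K,\ S\cap W=\emptyset)\ge c\,\frac{\operatorname{Cap}(K)}{\varphi(r)}\ \sigma_Q(S\text{ meets }B,\ S\cap W=\emptyset). \tag{7.1}$$

On the lattice, Cauchy–Schwarz applied to $\mu(S)1_{\{S\cap W=\emptyset\}}$ gives this inequality with the factor $c\operatorname{Cap}_n/\pi(rn,n)$. The two measures involved are the differences $h(K\cup W)-h(W)$ and $h(B\cup W)-h(W)$. For compact $W$, approximate $K$ and $W$ from outside by dyadic squares, and use Lemma 10, (6.3) and (6.1). An increasing limit then gives (7.1) for σ-compact $W$.

For a closed set $M$, define
$$M^\circ=\Big\{z\in M:\ \lim_{r\to0}\operatorname{Cap}\big(B(z,r)\setminus M\big)/\varphi(r)=0\Big\}.$$
This set is Borel, because the numerator is lower semicontinuous in $z$ and it suffices to consider dyadic $r$.

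**Lemma 12.** Let $Q$ be smooth, $M$ closed and $U$ open. For $\sigma_Q$-almost every $S$, if $S\cap U\subset M$ then $S\cap U\subset M^\circ$.

*Proof.* We may assume that $U\subset[Q]$. Put $G=U\setminus M$, and suppose that the lemma fails. By capacitability there are $\theta>0$ and a compact $T\subset U\cap M$ with two properties. First, the ratio defining $M^\circ$ has upper limit greater than $\theta$ at every point of $T$. Second,
$$\kappa:=\sigma_Q(S\text{ meets }T,\ S\cap G=\emptyset)>0 .$$

Let $O\subset U$ be an open neighbourhood of $T$, and put $W=G\setminus O$. Every $z\in T$ is the centre of a small square $\overline{B(z,3r)}\subset O$ such that $B(z,r)\cap G$ contains a compact set of capacity at least $\theta\varphi(r)$.

By the Besicovitch covering theorem, a bounded number of disjoint families of these squares cover $T$. So one such family $B_1,B_2,\dots$ satisfies
$$\sigma_Q\Big(S\text{ meets }\bigcup B_i,\ S\cap W=\emptyset\Big)\ge c\kappa .$$
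Let $K_i\subset B_i\cap G$ be the corresponding compact sets. Apply (7.1) with the avoided set $W\cup K_1\cup\dots\cup K_{i-1}$. This gives
$$\begin{aligned}
\sigma_Q(\emptyset\ne S\cap G\subset O)&\ge\sum_i\sigma_Q(S\text{ meets }K_i\text{ and avoids }W,K_1,\dots,K_{i-1})\\
&\ge c\theta\sum_i\sigma_Q(S\text{ meets }B_i\text{ and avoids }W,B_1,\dots,B_{i-1})\ \ge\ c'\theta\kappa .
\end{aligned}$$
As $O$ decreases to $T$, the event on the left decreases to the empty event, because $T\cap G=\emptyset$. This is a contradiction. ∎

### Proof of Theorem 3

**Step 1: construction of $\mathcal F[E]$.** Let $E$ be a quasi-polygon. By countable subadditivity we can choose polygons $P_j$ and decreasing open sets $O_k$ such that $\operatorname{Cap}(O_k)\to0$ and, for all $j\ge k$, $P_j$ agrees with $E$ on
$$Z_k=[-k,k]^2\setminus O_k .$$

The projection $\Pi\{S\cap O_k=\emptyset\}$ is the conditional expectation on $\mathcal G_k=\bigcap_K\mathcal F_{\mathbb C\setminus K}$, where $K$ ranges over the compact subsets of $O_k$. For smooth $Q$ and compact $Z$ in the interior of $[Q]$, Theorem 2(b) gives
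$$\sigma_Q(S\text{ meets }O_k)\le\sigma_Q(S\not\subset Z)+C_Z\operatorname{Cap}(O_k).$$
So the left side tends to zero, and $\bigvee\mathcal G_k=\mathcal F$. Hence $\Pi$-almost every $S$ lies in some $Z_k$.

It follows that $\mathcal F[E]:=\liminf\mathcal F_{P_j}$ has conditional expectation $\Pi\{S\subset E\}$. In particular it depends only on $E$. Multiplying projections shows that $E\mapsto\mathcal F[E]$ preserves intersections, so $\mathcal F[E]\cap\mathcal F[E^c]$ is trivial.

Let $\Pi_k=\Pi\{S\subset Z_k\}$. Take $g_1\in L^2(\mathcal F_{P_k})$ and $g_2\in L^2(\mathcal F_{P_k^c})$. Split each $g_i$ as $\Pi_kg_i+(g_i-\Pi_kg_i)$, and apply Lemma 11(a) to the four products. This gives
$$\Pi_k(g_1g_2)=(\Pi_kg_1)(\Pi_kg_2).$$
The two factors are measurable with respect to $\mathcal F[E]$ and $\mathcal F[E^c]$ respectively. The products $g_1g_2$ span $L^2$, and $\Pi_k$ increases to the identity. Therefore $\mathcal F[E]\vee\mathcal F[E^c]=\mathcal F$.

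So we have a Boolean homomorphism into $\mathbb B$. The σ-field $\mathcal F[E]$ is trivial exactly when $\mathcal F[E^c]=\mathcal F$. This means that almost every $S$ avoids $E$, that is, $\operatorname{Cap}(E)=0$. It remains to prove surjectivity.

**Step 2: a candidate set.** Let $\mathcal X=\liminf\mathcal F_{P_j}$ and $\mathcal Y=\liminf\mathcal F_{P'_j}$ be complementary elements of $\mathbb B$. Put
$$M_k=\bigcap_{j\ge k}\overline{P_j},\qquad L_k=\bigcap_{j\ge k}\overline{P'_j}.$$
The conditional expectation on $\mathcal X$ is $\Pi\{S\subset M_k\text{ for some }k\}$. The same holds for $\mathcal Y$ with $L_k$. Define $E=\bigcup_kM_k^\circ$.

We claim that $E$ is disjoint from every $L_k^\circ$. Otherwise, since both sequences increase, some $z$ lies in $M_k^\circ\cap L_k^\circ$ for some $k$.

Let $Q$ be the square $\overline{B(z,r)}$. By RSW, $\operatorname{Var}f_Q\ge c$. Also by RSW, shrinking the square by a factor close to one changes the crossing indicator with small probability, uniformly in $r$. So there is $\delta>0$, independent of $r$, with
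$$\sigma_Q\big(\emptyset\ne S\subset B(z,(1-\delta)r)\big)\ge c/2 .$$
By (6.2) and subadditivity,
$$\sigma_Q\big(S\text{ meets }B(z,(1-\delta)r)\setminus(M_k\cap L_k)\big)\to0\qquad\text{as }r\to0 .$$
Hence $\Pi\{\emptyset\ne S\subset M_k\cap L_k\}\ne0$. This contradicts the triviality of $\mathcal X\cap\mathcal Y$ and proves the claim.

**Step 3: $E$ is a quasi-polygon.** The products $g_1g_2$, with $g_1\in L^2(\mathcal X)$ and $g_2\in L^2(\mathcal Y)$, span $L^2$. Two disjoint compact sets can be separated by a polygon. So by Lemma 11, for $\Pi$-almost every $S$ there are $k$ and a polygon $P$ with
$$S\cap\partial P=\emptyset,\qquad S\cap P\subset M_k,\qquad S\setminus P\subset L_k .$$
Let $Z$ be bounded and open, and let $Q$ be a square with $\overline Z$ in its interior. There are countably many pairs $(k,P)$. By Lemma 12 and Step 2, for $\sigma_Q$-almost every $S$ we have in addition $S\cap E=S\cap P$.

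By inner regularity, all but $\varepsilon$ of the mass of $\sigma_Q$ is carried by finitely many Hausdorff-compact families of such sets, with a single polygon serving each family. Let $T$ be the union of all the sets in these families.

The union of one family is compact and avoids the boundary of its polygon. On that union, $E$ agrees with the polygon. Therefore $T\cap E$ and $T\setminus E$ are disjoint compact sets. Choose a polygon $P$ that contains the first and avoids the second.

Then $(E\triangle P)\cap Z$ lies in the open set $Z\setminus T$. This open set is met with $\sigma_Q$-measure at most $\varepsilon$. By Theorem 2(b), its capacity is at most $C_Z\varepsilon$.

**Step 4: $\mathcal X=\mathcal F[E]$.** Let $\mathcal U=\mathcal X\cap\mathcal F[E^c]$, and let $\mathcal U'$ be its complement in $\mathbb B$. Take $g_1\in L^2(\mathcal U)$ with mean zero, and $g_2\in L^2(\mathcal U')$.

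By Lemma 11, for $\sigma_{g_1g_2}$-almost every $S$ there are $k$ and a polygon $P$ with
$$\emptyset\ne S\cap\operatorname{int}P\subset M_k\setminus E .$$
By Lemma 12, this event is $\sigma_Q$-null for every smooth $Q$. Thus $f_Q$ is orthogonal to all such products $g_1g_2$, which means that $f_Q$ is $\mathcal U'$-measurable. Hence $\mathcal U'=\mathcal F$, and $\mathcal U$ is trivial.

The same argument shows that $\mathcal Y\cap\mathcal F[E]$ is trivial, because $E$ avoids every $L_k^\circ$. In the Boolean algebra $\mathbb B$, these two facts give $\mathcal X=\mathcal F[E]$. ∎
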